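\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\let\mc\mathcal
\let\mf\mathfrak
\let\ol\overline
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\HH}{\mathbf H}
\newcommand{\BB}{\mathbf B}
\newcommand{\be}{\mathbf e}
\newcommand{\bff}{\mathbf f}
\newcommand{\cris}{\mathrm{cris}}
\renewcommand{\H}{\operatorname{H}}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hgt}{ht}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[subsection]
\newtheorem{thm}[lem]{Theorem}
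\newtheorem{prop}[lem]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lem]{Remark}

\title{The number of K3 surfaces over a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the number of isomorphism classes of K3 surfaces over $\F_q$ is $q^{20}+O(q^{20-\delta})$ for an absolute constant $\delta>0$, uniformly in the characteristic, and we find the limiting distribution of their zeta functions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A moduli space of polarized K3 surfaces has dimension $19$, and so it has roughly $q^{19}$ points over $\F_q$. There is one such space for every even degree, however, and it is far from obvious that together they account for only finitely many surfaces over a given finite field. Lieblich, Maulik and Snowden \cite{LMS} proved, for $p\ge5$, that this finiteness holds over all finite fields of characteristic $p$ exactly when K3 surfaces over these fields satisfy the Tate conjecture. That conjecture is now a theorem in every characteristic \cite{NO,Maulik,Charles,MP,KMP,IIK}.

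The argument of \cite{LMS} passes through finiteness theorems for lattices and for twisted forms (on the latter, see also \cite{Takamatsu}, which leaves out the supersingular case in characteristic $2$), and it does not estimate the number of surfaces. Recently Brandhorst and Takada \cite{BT} gave an algorithm that lists the lattice data attached to ordinary K3 surfaces over a given field. We know of no earlier determination of the order of growth in $q$.

Here we replace finiteness by an asymptotic formula. Let $\mc K(q)$ be the set of isomorphism classes of K3 surfaces over $\F_q$; no polarization is fixed. For $X\in\mc K(q)$, let $\chi_X$ be the characteristic polynomial of Frobenius on $\H^2(X_{\ol\F_q},\Q_\ell(1))$. Let $\mu$ be the invariant probability measure on the component $\Or^-(22)$ of determinant $-1$ in the compact group $\Or(22)$, and write $\chi_g$ for the characteristic polynomial of a matrix $g$.

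\begin{mainthm}
There is a constant $\delta>0$ such that the following hold for every prime power $q$, with absolute implied constants.
\begin{enumerate}
\item We have $\#\mc K(q)=q^{20}+O(q^{20-\delta})$.
\item All but $O(q^{20-\delta})$ members of $\mc K(q)$ are ordinary, have Picard number $1$ over $\F_q$ and $2$ over $\ol\F_q$, and have no non-trivial automorphism over $\F_q$.
\item Let $\psi$ be a function of the coefficients of a monic real polynomial of degree $22$, with supremum and Lipschitz constant at most $1$. Then
$$\sum_{X\in\mc K(q)}\psi(\chi_X)=q^{20}\int_{\Or^-(22)}\psi(\chi_g)\,d\mu(g)+O(q^{20-\delta}).$$
\end{enumerate}
\end{mainthm}

In particular, $\mc K(q)$ is finite for every $q$, even or odd. Its size is what one would predict from an irreducible moduli space of dimension $20$, although no algebraic family of K3 surfaces has that many moduli. The extra factor of $q$ reflects the range of possible degrees. Indeed, in Picard number $1$ the Artin--Tate formula reads $|\disc\Pic(X)|\cdot\#\Br(X)=q\chi_X'(1)$, so parts (2) and (3) have the following consequence.

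\begin{corollary}
Choose $X$ uniformly from $\mc K(q)$. As $q\to\infty$, the quantity $q^{-1}|\disc\Pic(X)|\cdot\#\Br(X)$ converges in distribution to $\chi_g'(1)$, where $g$ is distributed according to $\mu$.
\end{corollary}

Part (3) is an analogue of Birch's theorem on elliptic curves \cite{Birch}. The exponent $\delta$ that our proof supplies is very small, and we do not determine the true size of the error.

The proof has three parts. In \S\ref{S:count} we count conjugacy classes of rational isometries of the K3 lattice, using the spectral gap for Hecke operators as in the work of Clozel, Oh and Ullmo \cite{COU}. In \S\ref{S:ord} we pass to ordinary surfaces by Taelman's lattice-theoretic description \cite{T20}. One direction of that description is conditional on semistable reduction, and we prove the good reduction statement that it requires. In \S\ref{S:nonord} we bound the remaining surfaces, using the CM liftings of Ito, Ito and Koshikawa \cite{IIK} in finite height and the Torelli theorem of Ogus \cite{O83} in the supersingular case.

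\medskip\noindent{\bf Notation.}
We write $k=\F_q$ with $q=p^f$, and $\ol X=X_{\ol k}$. We put $W=W(\ol k)$ and fix an isomorphism $\iota$ from an algebraic closure of $W[1/p]$ to $\C$. Implied constants are absolute unless we say otherwise, and \emph{bounded} means bounded by an absolute constant. The letters $a,b,\delta$ denote small positive absolute constants and $C$ a large one; their values may change from line to line. We freely use the facts that finite subgroups of $\GL_n(\Q)$ have order bounded in terms of $n$, and that an arithmetic group has finitely many conjugacy classes of elements of finite order.

\section{Counting isometries of the K3 lattice}\label{S:count}

\subsection{Isometries of K3 type}

Let $\Lambda$ be the even unimodular lattice of signature $(3,19)$, and put $V=\Lambda\otimes\Q$, $G=\Or(\Lambda\otimes\R)$ and $\Gamma=\Or(\Lambda)$. By a \emph{class} $[\gamma]$ we mean a $\Gamma$-conjugacy class in $\Or(V)$. Equivalently, it is an isomorphism class of pairs $(M,\gamma)$ with $M\cong\Lambda$ and $\gamma\in\Or(M\otimes\Q)$. The centralizer of $\gamma$ in $\Gamma$ is denoted $\Gamma_\gamma$.

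Let $\mc D$ be the symmetric space of positive $3$-planes in $\Lambda\otimes\R$, with a base point $o$. Each $z\in\mc D$ defines a Euclidean norm $|\cdot|_z$, by reversing the sign of the form on $z^\perp$. We scale the metric $d$ on $\mc D$ so that $|v|_{z'}\le\exp(d(z,z'))|v|_z$. The \emph{height} $\hgt(z)$ is the maximum of $|v|_z^{-1}$ over non-zero $v\in\Lambda$, and $\hgt(x)=\hgt(xo)$ for $x\in G$.

\begin{defn}
An element $g\in G$ is \emph{of K3 type} if it preserves a positive $3$-plane and acts on it with eigenvalues $1,\alpha,\ol\alpha$, where $\alpha\notin\R$. We call $\alpha,\ol\alpha$ its \emph{positive eigenvalues}; they do not depend on the plane.
\end{defn}

Let $\Phi_n$ be the $n$th cyclotomic polynomial, and put
$$\Delta(g)=\disc(\chi_g)\prod_{n\ge3,\ \deg\Phi_n\le22}\det\Phi_n(g)\prod_{j=-22}^{22}(\tr g-j).$$
This polynomial does not vanish identically on any component of $G$ or of $\Or(22)$. So the set where $|\Delta|\le\eta$ meets a fixed compact subset of either group in measure $O(\eta^a)$. Let $\mc E\subset G$ be the set of elements of K3 type with $\Delta\ne0$. It is open and closed in $\{\Delta\ne0\}$. Its elements have simple eigenvalues, consisting of $1$, $-1$ and ten conjugate pairs on the unit circle.

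The lattice $\Lambda_p=\Lambda\otimes\Z_p$ is a sum of hyperbolic planes $\langle\be_i,\bff_i\rangle$, $1\le i\le11$. Put $U=\Or(\Lambda_p)$. For $\lambda=(\lambda_1\ge\dots\ge\lambda_{11}\ge0)$, let $t_\lambda$ multiply $\be_i$ by $p^{-\lambda_i}$ and $\bff_i$ by $p^{\lambda_i}$, and put
$$S_\lambda=\Or(\Lambda[1/p])\cap Ut_\lambda U.$$
We abbreviate $(n,0,\dots,0)$ to $n$. Let $U_0\subset U$ be the stabilizer of the line spanned by $\be_1$ modulo $p$, and put $\Gamma_0=\Gamma\cap U_0$ and $S_f^0=\Or(\Lambda[1/p])\cap U_0t_fU_0$. By strong approximation, $\Gamma$ is transitive on the isotropic lines modulo $p$, and $\Or(\Lambda[1/p])U_0=\Or(V\otimes\Q_p)$. Thus $[\Gamma:\Gamma_0]=[U:U_0]\ll p^{20}$. The degrees $\deg S_\lambda=\#(\Gamma\backslash S_\lambda)$ and $\deg S_f^0=\#(\Gamma_0\backslash S_f^0)$ are given by the usual formulas for a split group:
\begin{equation}\label{E:deg}
\deg S_\lambda\ll p^{\sum(22-2i)\lambda_i},\qquad \deg S_f=q^{20}(1+O(p^{-1})),\qquad \deg S^0_f=q^{20}.
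\end{equation}

We call $\gamma\in S_f$ \emph{ordinary} if the integer $\tr(q\gamma)$ is prime to $p$.

\begin{lem}\label{L:ord}
An element $\gamma\in\Or(\Lambda[1/p])$ is an ordinary element of $S_f$ if and only if $\Lambda_p=\langle\be,\bff\rangle\perp M_0$, where $\gamma M_0=M_0$ and $\be,\bff$ is a hyperbolic pair of eigenvectors with eigenvalues $u/q$ and $q/u$, for some $u\in\Z_p^\times$. The $\Gamma_0$-conjugacy classes in $S_f^0$ correspond bijectively to the ordinary classes, and they have the same centralizers.
\end{lem}

\begin{proof}
If $\gamma\in S_f$, then $q\gamma$ has rank one modulo $p$. If its trace is a unit, it has a unique unit eigenvalue $u$. The corresponding idempotent of $\End(\Lambda_p)$ has the form $x\mapsto(x,\bff)\be$ with $(\be,\bff)=1$. The vectors $\be,\bff$ are eigenvectors with the stated eigenvalues, hence isotropic. They account for the whole index $[\Lambda_p+\gamma\Lambda_p:\Lambda_p]=q$, so $\gamma$ preserves their orthogonal complement $M_0$. The converse is clear.

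This description and Witt's theorem show that $S_f^0$ consists of the ordinary elements for which $\be$ and $\be_1$ span the same line modulo $p$. The last assertion follows from the transitivity of $\Gamma$ on isotropic lines.
\end{proof}

\begin{lem}\label{L:short}
Put $\epsilon_0=(21q)^{-11}$. Suppose that $\gamma\in\Or(V)$ satisfies $q\gamma\Lambda\subset\Lambda$ and $d(z,\gamma z)\le3$. Then the vectors $v\in\Lambda$ with $|v|_z<\epsilon_0$ generate a totally isotropic $\Q[\gamma]$-module.
\end{lem}

\begin{proof}
For two such vectors and $0\le i\le22$, the integer $((q\gamma)^iv,v')$ has absolute value less than $(21q)^i\epsilon_0^2\le1$.
\end{proof}

\subsection{Averages of Hecke kernels}

Fix a Haar measure on $G$. Put $\Omega=\{g\in G:d(o,go)\le3\}$ and $H=q^{C_0}$, where $C_0$ is a sufficiently large absolute constant. Let $(\Gamma',S)$ be $(\Gamma,S_\lambda)$ or $(\Gamma_0,S_f^0)$. For a function $\phi$ supported in $\Omega$, define
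$$I_S(\phi)=\int_{x\in\Gamma'\backslash G,\ \hgt(x)\le H}\ \sum_{\gamma\in S}\phi(x^{-1}\gamma x)\,dx.$$

\begin{prop}\label{P:kernel}
\begin{enumerate}
\item We have $I_{S_\lambda}(1_\Omega)\ll\deg S_\lambda\cdot\log^3q$.
\item If $S$ is $S_f$ or $S_f^0$, and $\phi$ has supremum and Lipschitz constant at most $L$, then
$$I_S(\phi)=\deg S\cdot\Big(\int_G\phi+O\big([\Gamma:\Gamma']^2Lq^{-b}\big)\Big).$$
\end{enumerate}
\end{prop}

The first step is to control the cusps. Let $n(x)$ be the number of $\gamma\in\Gamma$ with $d(xo,\gamma xo)\le10$.

\begin{lem}\label{L:cusp}
The integral of $n(x)$ over the part of $\Gamma\backslash G$ of height at most $H$ is $O(\log^3H)$. The remaining part has volume $O(H^{-1})$.
\end{lem}

\begin{proof}
By reduction theory \cite{Borel}, $\Gamma\backslash G$ is covered by finitely many rational translates of a Siegel set. A Siegel set lies within bounded distance of the chamber $\{a_1\ge a_2\ge a_3\ge1\}$ in a split torus of rank $3$. On it the height is comparable to $a_1$, and the measure has density $O(a_1^{-20}a_2^{-18}a_3^{-16})$ with respect to $d^\times a$. This gives the second claim. It also shows that the points of $\Gamma\backslash\mc D$ of height at most $H$ are covered by the images of $O(\log^3H)$ unit balls.

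If $xo$ lies in the unit ball about $z$, then $n(x)\le\#\{\gamma\in\Gamma:d(\gamma xo,z)\le11\}$. The right side is a function on $\Gamma\backslash G$ whose integral is a constant independent of $z$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:kernel}]
For $\phi$ supported in $\{d(o,go)\le5\}$, put $P_{\phi,x}(y)=\sum_{\gamma\in\Gamma'}\phi(x^{-1}\gamma y)$. At most $n(x)$ terms are non-zero, so in $L^2(\Gamma'\backslash G)$ we have $\|P_{\phi,x}\|^2\le n(x)\|\phi\|_\infty\|\phi\|_1$. Choose $\kappa\ge0$ of integral $1$, supported within $\epsilon$ of the identity, with $\|\kappa\|_\infty\ll\epsilon^{-231}$; here $231=\dim G$. Put $\phi_\epsilon(g)=\int\phi(gy)\kappa(y)\,dy$, and let $T_S$ be the Hecke operator of $S$. Unfolding gives
\begin{equation}\label{E:unfold}
\sum_{\gamma\in S}\phi_\epsilon(x^{-1}\gamma x)=\langle T_SP_{\phi,x},P_{\kappa,x}\rangle .
\end{equation}
We have $\|T_S\|\le\deg S$. Taking $\epsilon$ to be a small constant and $\phi$ the indicator function of $\{d(o,go)\le5\}$, we get
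\begin{equation}\label{E:triv}
\#\{\gamma\in S:d(xo,\gamma xo)\le4\}\ll n(x)\deg S.
\end{equation}
With Lemma~\ref{L:cusp}, this proves (1).

For (2), let $U'$ be $U$ or $U_0$ according as $\Gamma'$ is $\Gamma$ or $\Gamma_0$. Then $L^2(\Gamma'\backslash G)$ is the space of $U'$-fixed vectors in $L^2(\Or(\Lambda[1/p])\backslash(G\times\Or(V\otimes\Q_p)))$. By strong approximation, a vector fixed by the $p$-adic spin group is fixed by the identity component of $G$. If it is also fixed by $U'$ then it is constant, since $\Gamma'$ meets all four components of $G$.

Now Oh's theorem \cite[Theorem~1.1]{Oh} implies that, in a unitary representation of $\SO(V\otimes\Q_p)$ with no non-zero vector fixed by the spin group, unit vectors $w,w'$ fixed by $U'\cap\SO$ satisfy
$$|\langle t_fw,w'\rangle|\ll[U:U'](f+1)q^{-1/2}.$$
Hence $T_S$ has norm $O([\Gamma:\Gamma']q^{-1/3}\deg S)$ on functions of mean zero. Apply this in \eqref{E:unfold}, and use \eqref{E:triv} and the bound $|\phi-\phi_\epsilon|\ll L\epsilon$ to replace $\phi_\epsilon$ by $\phi$. We obtain
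$$\frac1{\deg S}\sum_{\gamma\in S}\phi(x^{-1}\gamma x)=\frac{\int_G\phi}{\vol(\Gamma'\backslash G)}+O\Big(Ln(x)\big(\epsilon+[\Gamma:\Gamma']q^{-1/3}\epsilon^{-231/2}\big)\Big).$$
Take $\epsilon=q^{-1/400}$ and integrate, using Lemma~\ref{L:cusp}.
\end{proof}

\subsection{Upper bounds for the number of classes}\label{SS:upper}

Let $\gamma\in S_\lambda$ be of K3 type, with $\lambda_1\le f$. Let $Q$ be the minimal polynomial of a positive eigenvalue $\alpha$, let $e$ be the multiplicity of $\alpha$, and put $E=\Q[x]/(Q)$, a CM field. There is an orthogonal decomposition
$$V=V_1\perp V_\alpha\perp V',\qquad V_1=\ker(\gamma-1),\quad V_\alpha=\ker Q(\gamma),$$
with $V'$ negative definite. The space $V_\alpha$ is hermitian of rank $e$ over $E$. It has signature $(1,e-1)$ at one real place and is definite at the others. The fixed locus of $\gamma$ in $\mc D$ is a product $\HH\times\BB$. Here $\HH$ is the real hyperbolic space of positive lines in $V_1\otimes\R$, and $\BB$ is the complex $(e-1)$-ball of $\gamma$-stable positive planes in $V_\alpha\otimes\R$. Let $\Gamma_1$ and $\Gamma_2$ be the images of $\Gamma_\gamma$ in $\Or(V_1)$ and $\Or(V_\alpha)$. These are arithmetic subgroups of the orthogonal group of $V_1$ and the unitary group of $V_\alpha$. Put
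$$\vol(\gamma)=\vol(\Gamma_2\backslash\BB),$$
which is $1$ if $e=1$. By the Kazhdan--Margulis theorem, $\vol(\gamma)\gg1$.

\begin{prop}\label{P:upper}
\begin{enumerate}
\item If $\lambda_1\le f$, the sum of $\vol(\gamma)$ over the classes of K3 type in $S_\lambda$ is $O(\deg S_\lambda\cdot\log^3q)$.
\item For $0<\eta<1$, the number of classes of K3 type in $S_f$ with $|\Delta(\gamma)|\le\eta$ is $O(q^{20}(\eta^a+\eta^{-1}q^{-b}))$. In particular, $O(q^{20-\delta})$ of them have $\Delta(\gamma)=0$.
\end{enumerate}
\end{prop}

\begin{lem}\label{L:weight}
For $\gamma$ as above, the set of $x\in\Gamma_\gamma\backslash G$ with $\hgt(x)\le H$ and $d(xo,\gamma xo)\le2$ has volume $\gg\vol(\gamma)$.
\end{lem}

\begin{proof}
Let $\HH(\epsilon)$ be the set of points of $\HH$ at which $\Lambda\cap V_1$ has a non-zero vector of length less than $\epsilon$. Define $\BB(\epsilon)$ in the same way using $\Lambda\cap V_\alpha$. By Lemma~\ref{L:short}, for $\epsilon\le\epsilon_0$ these sets are disjoint unions of horoballs, indexed by the isotropic lines of $V_1$ and the isotropic $E$-lines of $V_\alpha$. Let $\HH'$ and $\BB'$ be the complements of $\HH(\epsilon_0/2)$ and $\BB(\epsilon_0/2)$.

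Flowing along geodesics away from the cusps maps $\BB(\epsilon_0/2)$ equivariantly onto $\BB(\epsilon_0)$, and it multiplies volume by at least $2$. Therefore $\vol(\Gamma_2\backslash\BB')\ge\vol(\gamma)/2$. If $\dim\HH\ge2$, the same argument and the Kazhdan--Margulis theorem give $\vol(\Gamma_1\backslash\HH')\gg1$. This bound also holds when $\dim\HH=1$. Indeed, if $V_1$ is anisotropic, then $\HH'=\HH$ and the translation lengths in $\Gamma_1$ are logarithms of real quadratic units. If $V_1$ is isotropic, then $\Gamma_1$ is finite and $\HH'$ contains an interval of length $\gg1$. The case $\dim\HH=0$ is trivial.

The projections onto $V_1$, $V_\alpha$ and $V'$ are polynomials in $q\gamma$. Their denominators divide resultants of factors of its characteristic polynomial, so they are at most $q^C$. Non-zero vectors of $\Lambda\cap V'$ have length at least $1$. It follows that the height is at most $q^C$ on $\HH'\times\BB'$. Thus, for $C_0$ large, our set contains all $x$ such that $xo$ lies in the normal tube of radius $1$ over $\HH'\times\BB'$. The fixed locus is totally geodesic, $\mc D$ is non-positively curved, and stabilizers in $\Gamma$ have bounded order. So this tube has volume $\gg\vol(\Gamma_1\backslash\HH')\vol(\Gamma_2\backslash\BB')$ modulo $\Gamma_\gamma$.
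\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:upper}]
Fix a Lipschitz function $\phi_0\colon G\to[0,1]$, supported in $\Omega$ and equal to $1$ where $d(o,go)\le2$. Fix also a Lipschitz function $\theta\colon\R\to[0,1]$ that is $0$ on $[-1,1]$ and $1$ outside $[-2,2]$, and put $\theta_\eta(g)=\theta(\Delta(g)/\eta)$. Group the terms of $I_{S_\lambda}(\phi_0)$ by classes and unfold. By Lemma~\ref{L:weight}, each class of K3 type contributes $\gg\vol(\gamma)$. So (1) follows from Proposition~\ref{P:kernel}(1).

For (2), argue in the same way with $\phi_0(1-\theta_\eta)$, using Proposition~\ref{P:kernel}(2). This function has integral $O(\eta^a)$ and Lipschitz constant $O(\eta^{-1})$.
\end{proof}

\subsection{The main term}

Let $\psi$ be as in the Main Theorem. We write $\psi(g)$ for $\psi(\chi_g)$ and $\mu(\psi)$ for its integral over $\Or^-(22)$.

\begin{prop}\label{P:main}
Summing over the ordinary classes in $\mc E$, we have
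$$\sum_{[\gamma]}\frac{\psi(\gamma)}{\#\Gamma_\gamma}=5\mu(\psi)q^{20}+O(q^{20-\delta}).$$
\end{prop}

For small $p$ we shall use $S_f^0$. For large $p$ we use $S_f$, together with the next lemma.

\begin{lem}\label{L:corner}
The number of non-ordinary classes in $S_f\cap\mc E$ is $O(q^{20}p^{-1}\log^3q)$.
\end{lem}

\begin{proof}
If $f=1$ there are none, since a non-ordinary element has integral trace. Let $f\ge2$. Write the convolution of the indicator functions of $Ut_{f-1}U$ and $Ut_1U$ as $\sum m_\lambda1_{Ut_\lambda U}$. Only $\lambda$ with $\lambda_1\le f$ occur, and $m_f\ge1$. By \eqref{E:deg},
$$\sum_{\lambda\ne f}m_\lambda\deg S_\lambda\le\deg S_{f-1}\deg S_1-\deg S_f\ll q^{20}/p.$$

Let $\gamma=u_1t_fu_2$ be non-ordinary, with $u_i\in U$. Let $M\cong\Lambda$ be the lattice that agrees with $\Lambda$ away from $p$ and has $M_p=u_1t_1\Lambda_p$. The position of $\gamma M_p$ relative to $M_p$ is that of
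$$\gamma'=(u_1t_1)^{-1}\gamma(u_1t_1)=t_{f-1}u_2u_1t_1.$$
Let $\pi$ be the projector $x\mapsto(x,\bff_1)\be_1$. Modulo $p$ we have $q\gamma'\equiv\pi u_2u_1\pi\equiv\tr(q\gamma)\pi\equiv0$. So $(M,\gamma)$ is a class in $S_\lambda\cap\mc E$ for some $\lambda\ne f$. Moreover, $\gamma\Lambda_p$ is one of the $m_\lambda$ lattices in position $f-1$ relative to $M_p$ and in position $1$ relative to $\gamma M_p$. Thus $(M,\gamma)$ determines $(\Lambda,\gamma)$ up to $m_\lambda$ choices. Now apply Proposition~\ref{P:upper}(1).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:main}]
Let $0<\eta<1/2$, and keep $\phi_0$ and $\theta_\eta$ as above. For $g\in\mc E$ put $J(g)=\int_G\phi_0(x^{-1}gx)\,dx$. This is a class function, and $J\gg1$ since $g$ has a fixed point in $\mc D$. Define $\phi=\phi_0\theta_\eta\psi/J$ on $\mc E$ and $\phi=0$ elsewhere. Then
\begin{equation}\label{E:orb}
\int_G\phi(x^{-1}gx)\,dx=\theta_\eta(g)\psi(g)\qquad(g\in\mc E).
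\end{equation}

We claim that $\phi$ has Lipschitz constant $O(\eta^{-C})$. Let $g\in\mc E\cap\Omega$ with $|\Delta(g)|\ge\eta/2$, and let $z_g$ be its unique fixed point. By Lagrange interpolation, the eigenprojectors of $g$ have norm $O(\eta^{-C})$. The involution that is $1$ on $z_g$ and $-1$ on $z_g^\perp$ is a signed sum of them, so $d(o,z_g)\ll\log(1/\eta)$. If also $x^{-1}gx\in\Omega$, then likewise $d(o,x^{-1}z_g)\ll\log(1/\eta)$. So the integral defining $J(g)$ runs over matrices $x$ of norm $O(\eta^{-C})$, which form a set of volume $O(\eta^{-C})$. Hence $|J(g)-J(g')|\ll\eta^{-C}\|g-g'\|$ for two such elements, and the claim follows.

An element of $\mc E$ is determined up to conjugacy by its ten eigenangles in $(0,\pi)$ and the choice of the positive one. Its centralizer is $Z=\{\pm1\}^2\times\SO(2)^{10}$. Weyl's integration formula gives
$$\int_G\phi=\frac1{\vol Z}\int|D(\vartheta)|\int_G\phi(x^{-1}g_\vartheta x)\,dx\,d\vartheta,$$
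where $\vartheta$ runs over these data and the Jacobian $D$ depends only on the eigenvalues. The same formula holds for $\Or^-(22)$, except that no angle is singled out. That component has measure $1/2$ in $\Or(22)$. By \eqref{E:orb}, we conclude that
$$\int_G\phi=10\cdot\tfrac12\,\mu(\theta_\eta\psi)=5\mu(\psi)+O(\eta^a).$$

Let $S$ be $S_f$ or $S_f^0$. An element $\gamma\in S\cap\mc E$ preserves no non-zero isotropic subspace of $V$. By Lemma~\ref{L:short}, $\phi(x^{-1}\gamma x)\neq0$ therefore forces $\hgt(x)\le H$, and the truncation in $I_S(\phi)$ has no effect. Unfolding and applying Proposition~\ref{P:kernel}(2), we get
$$\sum_{[\gamma]}\frac{\theta_\eta(\gamma)\psi(\gamma)}{\#\Gamma'_\gamma}=\deg S\cdot\Big(5\mu(\psi)+O\big(\eta^a+[\Gamma:\Gamma']^2\eta^{-C}q^{-b}\big)\Big),$$
where the sum is over the $\Gamma'$-conjugacy classes in $S\cap\mc E$. Take $\eta=q^{-c}/3$, with $c>0$ small. If $p\le q^c$, use $S=S_f^0$ and Lemma~\ref{L:ord}. If $p>q^c$, use $S=S_f$, together with \eqref{E:deg} and Lemma~\ref{L:corner}. In both cases Proposition~\ref{P:upper}(2) removes the cutoff $\theta_\eta$.
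\end{proof}

\section{Ordinary surfaces}\label{S:ord}

\subsection{A criterion for good reduction}

The following result will be applied to K3 surfaces with complex multiplication. Earlier criteria restrict the prime or the degree: see Matsumoto \cite{Matsumoto}, who also uses the minimal model program, and Bragg and Yang \cite{BY}, who treat ordinary reduction when $p\ge5$ and some line bundle has degree prime to $p$.

\begin{prop}\label{P:good}
Let $K/\Q_p$ be finite, and let $Y$ be a K3 surface over $K$ with $\H^2(Y_{\ol K},\Q_\ell(1))$ unramified. Put $t=22-\rho(Y_{\ol K})$. Suppose that Frobenius has an algebraic eigenvalue $\alpha$ on this space, that all conjugates of $\alpha$ have absolute value $1$, and that $\alpha^n$ has degree $t$ over $\Q$ for all $n\ge1$. Then $Y$ has a smooth projective model over the ring of integers of a finite unramified extension of $K$.
\end{prop}

We may work over the ring of integers $\mc O$ of the maximal unramified extension $K^{\rm nr}$. Let $\varpi$ be a uniformizer.

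\begin{lem}\label{L:mmp}
The surface $Y$ has a normal projective model $\mc Y/\mc O$ with special fibre $mD$, where $D$ is prime, its normalization is a smooth K3 surface, and both $\mc Y$ and $D$ are regular outside a finite set.
\end{lem}

\begin{proof}
By \cite{CP,CJS}, there is a regular projective model $\mc X$ whose reduced special fibre $\sum D_i$ has simple normal crossings. It descends to a finite unramified extension, so a power of Frobenius acts on the groups below. Let $D_i^\circ\subset D_i$ be the complement of the other components. Absolute purity and proper base change give an exact sequence
$$\H^2(\mc X_{\ol k},\Q_\ell(1))\to\H^2(Y_{K^{\rm nr}},\Q_\ell(1))\to\bigoplus\H^1(D_i^\circ,\Q_\ell).$$
The middle term surjects onto $\H^2(Y_{\ol K},\Q_\ell(1))$, and the last term has positive weights. The kernel of $\H^2(\mc X_{\ol k},\Q_\ell(1))\to\bigoplus\H^2(D_i,\Q_\ell(1))$ has negative weights. So a power of $\alpha$ is an eigenvalue on $\H^2(D,\Q_\ell(1))$ for some component $D$. Its $t\ge2$ conjugates are also eigenvalues, and none is a root of unity. Thus $b_2(D)-\rho(D)\ge t$. In particular $D$ is not ruled, so it has non-negative Kodaira dimension.

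We now use the result of Takamatsu and Yoshikawa \cite[\S4]{TY}: for a projective $\Q$-factorial dlt pair of relative dimension $2$ over $\mc O$ whose reduced boundary contains the special fibre, the minimal model program runs and terminates, in any residue characteristic. Apply it to $(\mc X,\sum D_i)$. As $K_Y=0$, it does not change the generic fibre, and it ends with a $\Q$-factorial model $\mc Y$ on which the log canonical divisor is nef.

Suppose that $D$ is present at some stage, and let $\tilde D$ be the minimal resolution of its normalization $D^\nu$ at that stage. By adjunction, the log canonical divisor pulls back to $K_{\tilde D}+\Theta$ with $\Theta\ge0$. This class is $\Q$-effective, so it is not negative on a covering family of curves. Hence $D$ is never contracted.

On $\mc Y$, the log canonical divisor is nef and linearly equivalent to a vertical divisor. It is therefore numerically trivial, by Zariski's lemma. This forces $\Theta=0$ and $K_{\tilde D}\equiv0$. So the different on $D^\nu$ vanishes. Consequently $\mc Y$ and $D$ are regular at the codimension one points of $D$, and no other component meets $D$ along a curve. Since $\mc Y$ is $\Q$-factorial and the special fibre is connected, there is no other component.

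Finally, the closures of divisors on $Y$ give $22-t$ independent classes on $\tilde D$. They span a non-degenerate subspace orthogonal to the $r$ exceptional curves of $\tilde D\to D^\nu$. Since $b_2-\rho$ is a birational invariant, $b_2(\tilde D)\ge t+(22-t)+r$. A surface with numerically trivial canonical class has $b_2\le22$, with equality only for K3 surfaces. So $r=0$, and $D^\nu$ is a K3 surface.
\end{proof}

The remaining step is modelled on the inversion of adjunction argument of \cite{MSTWW}.

\begin{proof}[Proof of Proposition~\ref{P:good}]
Let $\nu\colon D^\nu\to D$ be the normalization, and put $\mc I_j=\mc O_{\mc Y}(-jD)$ and $\mc F_j=\mc I_j/\mc I_{j+1}$. The $\mc F_j$ are torsion-free sheaves on $D$. Outside a finite set, $\mc F_j=\mc F_1^{\otimes j}$ is invertible and $\mc F_m$ is trivial. Since $\Pic(D^\nu)$ is torsion-free, every $\mc F_j$ is trivial outside that set. So $\mc F_j$ embeds in $\nu_*\mc O_{D^\nu}$ with finite colength. We show that the colength is zero.

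Let $(R,\mf m)$ be the local ring of $\mc Y$ at a closed point, and let $I_j$, $F_j$ and $A$ be the stalks of $\mc I_j$, $\mc F_j$ and $\nu_*\mc O_{D^\nu}$. Choose a surjection $R^+\to A^+$ of absolute integral closures extending $R\to A$. Division by $\varpi^{j/m}$ maps $I_j$ into $R^+$, and it induces a map $F_j\to A^+$. This map is multiplication by an element $c$ such that $c^m$ is a unit at every height one prime of $A$. So $c$ is a unit of $A^+$. The ring $A$ is regular of characteristic $p$, hence a direct summand of every finite extension. It follows that $\H^2_{\mf m}(F_j)=\H^2_{\mf m}(A)\to\H^2_{\mf m}(A^+)$ is injective.

On the other hand, $\H^2_{\mf m}(R^+)=0$ by Bhatt's theorem \cite[Theorem~5.1]{Bhatt}, as $R$ is an excellent normal local domain of dimension $3$ with $p\in\mf m$. Therefore $\H^2_{\mf m}(I_j)\to\H^2_{\mf m}(F_j)$ is zero, and $\H^2_{\mf m}(I_{j+1})\to\H^2_{\mf m}(I_j)$ is onto for all $j$. Since $I_{j+m}=\varpi I_j$, multiplication by $\varpi$ is surjective on $\H^2_{\mf m}(I_j)$. This module has finite length, because $I_j$ is Cohen--Macaulay on the punctured spectrum. So it is zero. As $I_j$ is reflexive, we conclude that $A/F_j=\H^1_{\mf m}(F_j)=0$.

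Thus $2=\chi(\mc O_{mD})=\sum_{j<m}\chi(\mc F_j)=2m$, and $m=1$. Since $\mc O_D=\mc F_0=\nu_*\mc O_{D^\nu}$, the special fibre is smooth.
\end{proof}

\subsection{From surfaces to classes}

A \emph{chamber} of an even hyperbolic lattice $N$ is a connected component of the set of $x\in N\otimes\R$ with $x^2>0$ that are orthogonal to no vector of square $-2$. The Weyl group $\mc W$ is generated by the reflections in these vectors.

\begin{lem}\label{L:chamber}
If an isometry $\sigma$ of $N$ preserves two chambers, then an element of $\pm\mc W$ commuting with $\sigma$ takes one to the other.
\end{lem}

\begin{proof}
Exactly one element $w\in\pm\mc W$ takes the first chamber to the second, and $\sigma w\sigma^{-1}$ is another such element.
\end{proof}

\begin{lem}\label{L:bounded}
The number of $X\in\mc K(q)$ having a Frobenius-invariant ample class of degree at most $d$ is $O_d(q^{19})$.
\end{lem}

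\begin{proof}
Since $\Br(k)=0$, such a class comes from a line bundle on $X$. The stack of primitively polarized K3 surfaces of a given degree is separated, Deligne--Mumford and of finite type over $\Z$, with fibres of dimension $19$.
\end{proof}

Let $\gamma\in S_f$ be ordinary and of K3 type, with $u$ as in Lemma~\ref{L:ord}. Let $\NS(\gamma)\subset\Lambda$ consist of the vectors fixed by a power of $\gamma$; it is preserved by $\gamma$. An irreducible factor of $\chi_\gamma$ having neither $u/q$ nor $q/u$ as a root is integral, hence cyclotomic by Kronecker's theorem. These two roots are complex conjugate. So $\gamma$ has irreducible characteristic polynomial on $\NS(\gamma)^\perp$, and the same argument applies to each power of $\gamma$.

\begin{defn}
The class $[\gamma]$ is \emph{$\iota$-positive} if $\iota(u/q)$ is a positive eigenvalue of $\gamma$. It is \emph{geometric} if, in addition, $\gamma$ preserves a chamber of $\NS(\gamma)$.
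\end{defn}

\begin{prop}\label{P:taelman}
The ordinary members $X$ of $\mc K(q)$ correspond bijectively to the geometric classes $[\gamma]$. Under this correspondence $\chi_X=\chi_\gamma$ and $\NS(\ol X)=\NS(\gamma)$, and $\Aut(X)$ is the stabilizer in $\Gamma_\gamma$ of a $\gamma$-stable chamber.
\end{prop}

\begin{proof}
Taelman \cite[Theorems~A and~B]{T20}, building on work of Nygaard and Yu, attaches a triple to $X$. It consists of the Betti lattice $M$ of the canonical lift, formed using $\iota$, an endomorphism $q\gamma$ of $M$ inducing Frobenius, and the ample cone. He proves that this functor is fully faithful, and that $\gamma$ has the structure described in Lemma~\ref{L:ord}. He also shows that the eigenlines for $\iota(u/q)^{\pm1}$ are $\H^{0,2}$ and $\H^{2,0}$. So the class is geometric. By Lemma~\ref{L:chamber}, it determines the triple up to isomorphism.

Conversely, start from a geometric class. The proof of \cite[Theorem~B]{T20} constructs a K3 surface $Y$ over $W(k)[1/p]$ with Betti lattice $M$ and geometric N\'eron--Severi group $\NS(\gamma)$. Its $\ell$-adic cohomology is unramified, with Frobenius $q\gamma$. The proof then shows that the triple comes from a surface over $k$, provided that $Y$ satisfies a semistable reduction hypothesis $(\star)$. That hypothesis holds if $Y$ has potentially good reduction, which it does by Proposition~\ref{P:good} with $\alpha=u/q$.
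\end{proof}

\begin{remark}
The condition of $\iota$-positivity is not listed among the axioms in \cite{T20} (compare \cite{BT}). It is what makes the Hodge structure used there that of a K3 surface. It changes our count by a factor of $10$.
\end{remark}

\subsection{The number of ordinary surfaces}

\begin{prop}\label{P:ordcount}
The Main Theorem holds with $\mc K(q)$ replaced by the set of its ordinary members.
\end{prop}

An ordinary class in $\mc E$ has characteristic polynomial $(x^2-1)Q(x)$, with $Q$ irreducible of degree $20$. Any of the ten conjugate pairs of roots of $Q$ may be the positive one.

\begin{lem}\label{L:ten}
For fixed $Q$, the sum of $1/\#\Gamma_\gamma$ over the ordinary classes in $\mc E$ with characteristic polynomial $(x^2-1)Q$ and a prescribed pair of positive eigenvalues does not depend on the pair.
\end{lem}

\begin{proof}
Two different pairs give two real places of the maximal totally real subfield $E^+$ of $E=\Q[x]/(Q)$. By class field theory, some $c\in E^+$ is negative at exactly these two places and is a norm from $E$ at every finite place. Write $c=y\ol y$, with $y$ a finite id\`ele of $E$.

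Given $(M,\gamma)$ with the first pair positive, replace the form on $V_\alpha$ by $(c\,\cdot,\cdot)$. Replace $M\otimes\hat\Z$ by its image under the map that is $y^{-1}$ on $V_\alpha$ and the identity on $V_\alpha^\perp$. The new pair is isomorphic to $(M,\gamma)$ at every finite prime. It again has signature $(3,19)$, but now the second pair is positive. This construction is functorial and invertible, so it is an equivalence of groupoids.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:ordcount}]
By Propositions~\ref{P:taelman} and~\ref{P:upper}(2), we may discard the surfaces with $\Delta=0$. By Proposition~\ref{P:main} and Lemma~\ref{L:ten}, the sum over the $\iota$-positive classes in $\mc E$ satisfies
\begin{equation}\label{E:half}
\sum_{[\gamma]}\frac{\psi(\gamma)}{\#\Gamma_\gamma}=\tfrac12\mu(\psi)q^{20}+O(q^{20-\delta}).
\end{equation}
For such a class, $\NS(\gamma)$ has rank $2$. It contains primitive vectors $\xi_\pm$ with $\gamma\xi_\pm=\pm\xi_\pm$.

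Suppose first that $\xi_-^2=-2$, and let $s$ be the reflection in $\xi_-$. Then $s\gamma\in S_f$ is of K3 type, and $\Delta(s\gamma)=0$. Its fixed lattice is hyperbolic of rank $2$. The Weyl group of that lattice centralizes $s\gamma$ and has at most two orbits on the reflections. So the class of $s\gamma$ determines that of $\gamma$ up to two choices. By Proposition~\ref{P:upper}(2), there are $O(q^{20-\delta})$ classes of this kind.

For every other class, $\xi_+$ lies in a chamber, which is then $\gamma$-stable. So the class comes from a surface $X$ with Picard numbers $1$ and $2$ over $k$ and $\ol k$, and $\Gamma_\gamma=\{\pm1\}\times\Aut(X)$. Suppose that $1\ne g\in\Aut(X)$. If $g$ were trivial on $V_\alpha$, it would be the reflection in $\xi_-$. That reflection is not integral, because $\Lambda$ is even unimodular and $\xi_-^2\ne-2$. Since $Q$ is irreducible, $g$ therefore fixes no non-zero vector of $V_\alpha$, and $\xi_+\in\Lambda^g\subset\NS(\gamma)$. As $g$ has finite order, there are finitely many possibilities for the lattice $\Lambda^g$, independently of $q$. Each has finitely many conjugacy classes of isometries of order at most $2$, and $\gamma$ restricts to one of them. So $\xi_+^2$ is bounded, and by Lemma~\ref{L:bounded} there are $O(q^{19})$ such surfaces.

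All remaining classes have $\#\Gamma_\gamma=2$, and the result follows from \eqref{E:half}.
\end{proof}

\section{Non-ordinary surfaces are rare}\label{S:nonord}

\subsection{Finite height}

\begin{prop}\label{P:finite}
The number of $X\in\mc K(q)$ of finite height $h\ge2$ is $O(q^{20-\delta})$.
\end{prop}

Let $X$ be such a surface. Let $T_\ell$ and $T_\cris$ be the orthogonal complements of $\NS(\ol X)$ in $\H^2(\ol X,\Q_\ell(1))$ and $\H^2_\cris(\ol X/W)[1/p]$. Write $\gamma$ for $q^{-1}$ times the geometric Frobenius on $\H^2$, and $\varphi$ for the crystalline Frobenius. By the Tate conjecture and \cite[Theorem~1]{T16}, the characteristic polynomial of $\gamma$ on $T_\ell$ is $Q^e$, with $Q$ irreducible and not cyclotomic. The CM field $E=\Q[x]/(Q)$, generated by $\gamma$, has a unique place $v\mid p$ at which $\gamma$ has positive valuation. Moreover,
\begin{equation}\label{E:place}
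[E_v:\Q_p]=h/e,\qquad\#(\mc O_v/\gamma\mc O_v)=q^{1/e}.
\end{equation}
Let $B$ be the $\Q$-algebra of endomorphisms of $T_\ell$ induced by algebraic cycles on $X\times X$, and let $*$ be the adjoint involution. We extend elements of $B$ by zero on $\NS(\ol X)$.

\begin{thm}[Ito--Ito--Koshikawa]\label{T:iik}
\begin{enumerate}
\item The algebras $B\otimes\Q_\ell$, for $\ell\ne p$, and $B\otimes\Q_p$ are the commutants of $\gamma$ in $\End(T_\ell)$ and $\End(T_\cris,\varphi)$. The involution $*$ is positive. In particular, $B$ is central simple of degree $e$ over $E$, and $B_v$ is a division algebra.
\item Let $E'\subset B$ be a $*$-stable maximal subfield, let $w$ be its place over $v$, and let $K'$ be the completed maximal unramified extension of $E'_w$. Then $\ol X$ has a projective lift $\mc X$ over $\mc O_{K'}$, whose Hodge filtration is defined by the Lubin--Tate lift of the formal Brauer group with its $\mc O_w$-action. The Hodge classes in $\H^2(\mc X_\C,\Q(1))$ form the space $\NS(\ol X)\otimes\Q$. The field $E'$ acts on their orthogonal complement by Hodge endomorphisms, compatibly with its actions on $T_\ell$ and $T_\cris$.
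\end{enumerate}
\end{thm}

Part (1) is the Tate conjecture for $X\times X$, in its $\ell$-adic and crystalline forms \cite[\S10]{IIK}, together with the Hodge standard conjecture \cite{IIK2}. Part (2) is the lifting constructed in \cite[\S\S7--9]{IIK}. One applies it to a maximal torus of the group $I$ of that paper lying over the norm one torus of $E'$. Both parts hold for all $p$.

When $e>1$, the pair (lattice, $\gamma$) does not determine the Hodge structure of a lift. We therefore record one more endomorphism, and then average over it. Let $L_X$ be the lattice of $\beta\in B$ with $\beta^*=-\beta$ that preserve $\H^2_\cris(\ol X/W)$ and all the groups $\H^2(\ol X,\Z_\ell(1))$. It has rank $n=e^2[E:\Q]/2$, and the form $-\tr(\beta\beta')$ is positive definite on it. Call $\beta$ \emph{regular} if $E[\beta]$ is a field of degree $e$ over $E$. The other elements of $L_X$ lie in a proper Zariski closed subset.

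Fix a regular $\beta\in L_X$. Apply Theorem~\ref{T:iik} with $E'=E[\beta]$, and put $M=\H^2(\mc X_\C,\Z(1))$. Both $\beta$ and $\gamma$ act on $M\otimes\Q$, with $\gamma$ acting on $\NS(\ol X)$ as Frobenius. The isometry $\gamma$ is of K3 type, and its space $V_\alpha$ is the transcendental part.

\begin{lem}\label{L:split}
There is an even unimodular lattice $M'\subset M\otimes\Q$, equal to $M$ away from $p$, with $cM\subset M'\subset c^{-1}M$ for a bounded integer $c$, such that
$$M'\otimes\Z_p=(M_+\oplus M_-)\perp M_0.$$
Here $M_+$ is a free $\mc O_w$-module of rank one, $M_-$ is its dual, and $M_0=\H^2_\cris(\ol X/W)^{\varphi=p}$.
\end{lem}

\begin{proof}
Put $M_p=M\otimes\Z_p$. Decompose $M\otimes\Q_p=V_+\oplus V_0\oplus V_-$ according to the sign of the valuations of the eigenvalues of $\gamma$. By the description of the Hodge filtration, the Galois group of $K'$ acts trivially on $V_0$. It acts on $V_+$ and $V_-$ through a Lubin--Tate character and its dual, with image $\mc O_w^\times$. So $M_+=M_p\cap V_+$ is an $\mc O_w$-module. Also, $M_p$ is stable under the operator $(y,1,y^{-1})$, where $y=2$ if $p$ is odd and $y=3$ if $p=2$. The three projections are polynomials in this operator with bounded denominators. Hence $\bigoplus(M_p\cap V_i)$ has bounded index in $M_p$.

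The Newton--Hodge decomposition \cite{Katz} shows that $M_0\otimes W$ is an orthogonal direct summand of $\H^2_\cris(\ol X/W)$. Thus $M_0$ is a unimodular lattice in $V_0$, and it is stable under $\gamma$ and $\beta$. By \cite[Theorem~14.6]{BMS}, the crystalline lattice is obtained from $M_p$ by the Breuil--Kisin functor, which is compatible with tensor and symmetric powers. It follows that $M_0$ is even and contains $M_p\cap V_0$. Let $M_-\subset V_-$ be the dual of $M_+$. The even unimodular lattice $M_+\oplus M_-\oplus M_0$ contains $\bigoplus(M_p\cap V_i)$, whose discriminant has bounded $p$-part. So the index is bounded.
\end{proof}

Thus $(M',\gamma)$ is a class in $S_\lambda$, where the $p^{\lambda_i}$ are the elementary divisors of $M_+/\gamma M_+\cong(\mc O_v/\gamma)^e$. By \eqref{E:place}, $\lambda$ is the partition of $f$ into $h$ parts differing by at most $1$, and its parts come in groups of $e$ equal ones.

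Let $L_\gamma$ be the lattice of skew endomorphisms of $M'$ that commute with $\gamma$ and vanish on $V_\alpha^\perp$, with the form $-\tr(\beta\beta')$. Then $\beta\in L_\gamma$. The lattices $L_X$ and $L_\gamma$ are isometric away from $p$. At $p$ they have a common orthogonal summand, coming from $M_0$. The complementary summands are the maximal order of $B_v$ and the ring of $e\times e$ matrices over $\mc O_v$, each with the same multiple of its reduced trace form. If $q_v\le q^{1/e}$ is the order of the residue field at $v$, it follows that
\begin{equation}\label{E:disc}
\disc L_X=q_v^{e(e-1)}|\disc L_\gamma|\le q^{e-1}|\disc L_\gamma|.
\end{equation}

\begin{lem}\label{L:torelli}
A given isomorphism class of triples $(M',\gamma,\beta)$ arises from a bounded number of pairs $(X,\beta)$ with $X\in\mc K(q)$.
\end{lem}

\begin{proof}
The group $\NS(\ol X)$ is saturated in the $\ell$-adic and crystalline lattices (see \cite[\S2.2]{LMS}). So it is the set of vectors of $M'$ fixed by a power of $\gamma$. The ample cone is a $\gamma$-stable chamber in it. By Lemma~\ref{L:chamber}, this chamber is unique up to automorphisms of the triple. Once it is fixed, there are boundedly many choices for $M$. There are at most $20$ choices for the Hodge structure, since $\H^{2,0}$ is an eigenline of $E'$.

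Suppose that all these data agree for $(X,\beta)$ and $(X',\beta')$. The Torelli theorem gives an isomorphism between the geometric generic fibres of the two lifts. It respects a class that is ample on both special fibres, so it specializes to an isomorphism $g\colon\ol X\to\ol X{}'$ by \cite{MM}. On $\ell$-adic cohomology, $g$ commutes with Frobenius and takes $\beta$ to $\beta'$. Automorphisms of a K3 surface act faithfully on $\ell$-adic cohomology \cite[Theorem~1.4]{Keum}, so $g$ is defined over $k$. Finally, the image of $\Aut(X)$ in $B^\times$ is integral and unitary for a positive involution. It is therefore finite, of bounded order, and the orbit of $\beta$ under it is bounded.
\end{proof}

\begin{lem}\label{L:beta}
Fix the class $[\gamma]$, and let $\BB$ be its ball, as in \S\ref{SS:upper}. Let $N_\gamma(R)$ be the number of $\Gamma_\gamma$-orbits of regular $\beta\in L_\gamma$ that preserve a plane $z_\beta\in\BB$ and satisfy $-\tr\beta^2\le R^2$. Then
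$$\limsup_{R\to\infty}R^{-n}N_\gamma(R)\ll\vol(\gamma)\,|\disc L_\gamma|^{-1/2}.$$
\end{lem}

\begin{proof}
For $z\in\BB$, let $|\beta|_z$ be the Hilbert--Schmidt norm. With respect to it, $L_\gamma$ has covolume $|\disc L_\gamma|^{1/2}$. Let $\nu_R(z)$ be the number of regular $\beta\in L_\gamma$ with $|\beta|_z\le8R$. An element $\beta$ counted by $N_\gamma(R)$ has $|\beta|_z\le8R$ on the unit ball about $z_\beta$. Its stabilizer in $\Gamma_2$ is finite, hence of bounded order. Therefore
$$N_\gamma(R)\ll\int_{\Gamma_2\backslash\BB}\nu_R(z)\,dz .$$
Uniformly on compact sets, $\limsup R^{-n}\nu_R(z)\ll|\disc L_\gamma|^{-1/2}$. It remains to see that the cusps are negligible. For this we let the constants depend on $\gamma$.

There are cusps only when $E$ is imaginary quadratic and $e\ge2$. At a cusp, the unitary Lie algebra $L_\gamma\otimes\Q$ has a rational grading $\bigoplus_{|i|\le2}\mf u_i$ with $\dim\mf u_{\pm2}=1$ and $\dim\mf u_i=\dim\mf u_{-i}$. The stabilizer of the isotropic line is $\bigoplus_{i\ge0}\mf u_i$. In a Siegel set with coordinate $\tau\ge1$, we have $|\beta|_z\asymp\sum\tau^{-i}|\beta_i|$, and the measure is $O(\tau^{-2(e-1)})\,d\tau/\tau$. A regular $\beta$ preserves no $E$-line, so $\nu_R(z)=0$ unless $\tau\ll R$. In that range,
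$$\nu_R(z)\ll\prod_i(1+R\tau^i)^{\dim\mf u_i}\ll R^n(1+\tau^2/R).$$
So the region $\tau\ge\tau_0$ contributes $O(R^n(\tau_0^{-2}+R^{-1}\log R))$. Let $R$, and then $\tau_0$, tend to infinity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:finite}]
Fix $h$, $e$ and $[E:\Q]$, which determine $\lambda$ and $n$. Take any finite set of surfaces $X$ with these invariants. For each of them, the number of regular $\beta\in L_X$ with $-\tr\beta^2\le R^2$ is asymptotic to a constant times $R^n(\disc L_X)^{-1/2}$. Give each resulting triple $(M',\gamma,\beta)$ the weight $R^{-n}|\disc L_\gamma|^{1/2}$, and let $R\to\infty$. By \eqref{E:disc}, each surface supplies total weight $\gg q^{-(e-1)/2}$. By Lemmas~\ref{L:torelli} and~\ref{L:beta}, each of the finitely many classes $[\gamma]$ receives weight $O(\vol(\gamma))$. So the number of surfaces is
$$\ll q^{(e-1)/2}\sum_{[\gamma]}\vol(\gamma),$$
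where the sum is over the classes in $S_\lambda$ that occur. We bound it using Proposition~\ref{P:upper} and \eqref{E:deg}.

If $e\ge2$, the parts of $\lambda$ come in groups of $e$ equal ones. Hence $\deg S_\lambda\ll q^{21-e}$, and we get $O(q^{39/2}\log^3q)$.

If $e=1$ and $f\ge2$, then $\lambda_1\le\lceil f/2\rceil\le2f/3$. Hence $\deg S_\lambda\ll q^{58/3}$, and we get $O(q^{58/3}\log^3q)$.

If $f=1$, then $e=1$ by \eqref{E:place}, and $S_\lambda=S_1$. All eigenvalues of $\gamma$ have valuation greater than $-1$, and $p\tr\gamma\in\Z$. So $\tr\gamma\in\Z$, whence $\Delta(\gamma)=0$, and Proposition~\ref{P:upper}(2) applies.
\end{proof}

\subsection{Supersingular surfaces}

\begin{prop}\label{P:ss}
The number of supersingular $X\in\mc K(q)$ is $O(q^{19}\log^2q)$.
\end{prop}

For such a surface, the Tate conjecture shows that $N=\NS(\ol X)$ has rank $22$. We have $N^\vee/N\cong\F_p^{2s}$, where $1\le s\le10$ is the Artin invariant \cite{Artin,O79}. The arithmetic Frobenius acts on $N$ by an isometry $\sigma$ of finite order, which fixes an ample class.

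\begin{lem}\label{L:mass}
Let $p>23$ and fix $s$. Consider pairs $(N,\sigma)$, where $N$ is an even lattice of signature $(1,21)$ with $N^\vee/N\cong\F_p^{2s}$, and $\sigma$ is an isometry of finite order fixing a positive vector. Suppose that each eigenvalue of $\sigma$ on $(N^\vee/N)\otimes\ol k$ has multiplicity at most $f$. There are $O(q^{11-s}\log^2q)$ such pairs, up to isomorphism.
\end{lem}

\begin{proof}
The order of $\sigma$ is bounded and involves only primes at most $23$. Put $N_j=\ker\Phi_j(\sigma)$. The sum of the $N_j$ has bounded index in $N$, prime to $p$. So it suffices to count the pairs $(N_j,\sigma)$ for each $j$ and multiply. These are quadratic lattices for $j\le2$ and hermitian lattices for $j\ge3$, and they are definite for $j\ge2$. Their discriminants are bounded away from $p$. At $p$ we can write $N_j\otimes\Z_p=N'\perp N''(p)$, with $N'$ and $N''$ unimodular and $\sigma$-stable. In particular, the pairs fall into boundedly many genera. Fix one, and let $a_\zeta$ and $b_\zeta$ be the multiplicities of an eigenvalue $\zeta$ on $N''$ and $N'$.

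If $j\le2$ and $N_j$ has rank $1$, or is isotropic of rank $2$, then the genus has boundedly many classes. In the second case this is because the discriminant is bounded after rescaling by $p$ if necessary.

In the other cases, let $\mathbf G$ be the special orthogonal or unitary group of $N_j\otimes\Q$, regarded as a group over $\Q$, and put $\mf g=\operatorname{Lie}\mathbf G\cap\End(N_j)$. A basis of $\mf g$ defines measures on $\mathbf G(\R)$ and on each $\mathbf G(\Q_\ell)$. The mass formula \cite{Weil} reads
$$\sum_i\vol(\Gamma_i\backslash\mathbf G(\R))=2\prod_\ell\vol(K_\ell)^{-1}.$$
Here $\Gamma_i$ runs over the stabilizers of the classes in the genus, and $K_\ell$ is the stabilizer of $N_j\otimes\Z_\ell$.

At the primes $\ell\le23$ there are finitely many possibilities for the local factor. At the other primes the stabilizer is a smooth group scheme, and it is reductive unless $\ell=p$. So the factor at $p$ is bounded, and the product is comparable to a product of values of $L$-functions at positive integers. The only such value that is not bounded occurs for $\SO(2)$. It is the value at $1$ of a quadratic Dirichlet $L$-function of conductor $O(p)$, and so it is $O(\log p)$.

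Now measure $\mathbf G(\R)$ using the trace form. This multiplies the left side by $|\disc\mf g|^{1/2}$ and makes each term $\gg1$, as in \S\ref{SS:upper}. Away from $p$, the discriminant of $\mf g$ is bounded. At $p$, the trace form is unimodular on the two diagonal blocks. On the off-diagonal block it is $p$ times a unimodular form of rank $\sum a_\zeta b_\zeta$. So the genus has $O(p^{\frac12\sum a_\zeta b_\zeta})$ classes, with an extra factor of $\log p$ only if $j\le2$.

Finally, $a_\zeta\le f$, and the $b_\zeta$ for all $j$ add up to $22-2s$. Multiplying over $j$ gives the result.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:ss}]
Suppose first that $p\le23$. Then there are finitely many pairs $(N,\sigma)$, independently of $q$. By Lemma~\ref{L:chamber}, there are also finitely many triples consisting of $N$, $\sigma$ and the ample cone. So $X$ has an invariant ample class of bounded degree, and Lemma~\ref{L:bounded} applies.

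Now let $p>23$. Put $A=(pN^\vee/pN)\otimes\ol k$, a non-degenerate quadratic space of dimension $2s$, and let $\varphi$ act on it through the $p$th power map of $\ol k$. The kernel $\mc P$ of $N\otimes\ol k\to\H^2_{\rm dR}(\ol X)$ is a maximal isotropic subspace of $A$. By Ogus \cite[\S3]{O79}, the intersection $\mc P\cap\varphi\mc P\cap\dots\cap\varphi^{s-1}\mc P$ is a line $\ol k\omega$. This line determines $\mc P$, and the vectors $\varphi^i\omega$, for $i\ge0$, span $A$.

By the crystalline Torelli theorem \cite{O83}, an isometry between N\'eron--Severi lattices that preserves $\mc P$ and the ample cone comes from a unique isomorphism of surfaces. If the isometry commutes with $\sigma$, uniqueness shows that the isomorphism is defined over $k$. The group $\pm\mc W$ preserves $\mc P$. So, by Lemma~\ref{L:chamber}, $X$ is determined by $(N,\sigma)$ and the line $\ol k\omega$.

Since $X$ is defined over $k$, this line is stable under $\sigma\varphi^f$. It is thus a $k$-point on a $k$-form of a quadric of dimension $2s-2$, and there are $O(q^{2s-2})$ choices for it. Stability also shows that $\omega,\dots,\varphi^{f-1}\omega$ generate $A$ over $\ol k[\sigma]$. So the eigenvalues of $\sigma$ on $A$ have multiplicity at most $f$. By Lemma~\ref{L:mass}, the number of surfaces with Artin invariant $s$ is $O(q^{9+s}\log^2q)$, and $s\le10$.
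\end{proof}

\subsection{Proof of the Main Theorem}

A K3 surface over $k$ is ordinary, of finite height at least $2$, or supersingular. By Propositions~\ref{P:finite} and~\ref{P:ss}, there are $O(q^{20-\delta})$ surfaces of the last two kinds. All three assertions now follow from Proposition~\ref{P:ordcount}. \qed

\begin{thebibliography}{99}

\bibitem{Artin} M.~Artin, \emph{Supersingular K3 surfaces}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{7} (1974).

\bibitem{Bhatt} B.~Bhatt, \emph{Cohen--Macaulayness of absolute integral closures}, arXiv:2008.08070.

\bibitem{BMS} B.~Bhatt, M.~Morrow and P.~Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES \textbf{128} (2018).

\bibitem{Birch} B.~Birch, \emph{How the number of points of an elliptic curve over a fixed prime field varies}, J. London Math. Soc. \textbf{43} (1968).

\bibitem{Borel} A.~Borel, \emph{Introduction aux groupes arithm\'etiques}, Hermann, 1969.

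\bibitem{BY} D.~Bragg and Z.~Yang, \emph{Twisted derived equivalences and isogenies between K3 surfaces in positive characteristic}, Algebra Number Theory \textbf{17} (2023).

\bibitem{BT} S.~Brandhorst and Y.~Takada, \emph{Pointless K3 surfaces over finite fields}, arXiv:2611.06366.

\bibitem{Charles} F.~Charles, \emph{The Tate conjecture for K3 surfaces over finite fields}, Invent. Math. \textbf{194} (2013).

\bibitem{COU} L.~Clozel, H.~Oh and E.~Ullmo, \emph{Hecke operators and equidistribution of Hecke points}, Invent. Math. \textbf{144} (2001).

\bibitem{CJS} V.~Cossart, U.~Jannsen and S.~Saito, \emph{Desingularization: invariants and strategy}, Lecture Notes in Math. 2270, Springer, 2020.

\bibitem{CP} V.~Cossart and O.~Piltant, \emph{Resolution of singularities of arithmetical threefolds}, J. Algebra \textbf{529} (2019).

\bibitem{IIK} K.~Ito, T.~Ito and T.~Koshikawa, \emph{CM liftings of K3 surfaces over finite fields and their applications to the Tate conjecture}, Forum Math. Sigma \textbf{9} (2021).

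\bibitem{IIK2} K.~Ito, T.~Ito and T.~Koshikawa, \emph{The Hodge standard conjecture for self-products of K3 surfaces}, J. Algebraic Geom. \textbf{34} (2025).

\bibitem{Katz} N.~Katz, \emph{Slope filtration of $F$-crystals}, Ast\'erisque \textbf{63} (1979).

\bibitem{Keum} J.~Keum, \emph{Orders of automorphisms of K3 surfaces}, Adv. Math. \textbf{303} (2016).

\bibitem{KMP} W.~Kim and K.~Madapusi Pera, \emph{$2$-adic integral canonical models}, Forum Math. Sigma \textbf{4} (2016); erratum, \textbf{8} (2020).

\bibitem{LMS} M.~Lieblich, D.~Maulik and A.~Snowden, \emph{Finiteness of K3 surfaces and the Tate conjecture}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{47} (2014); arXiv:1107.1221.

\bibitem{MSTWW} L.~Ma, K.~Schwede, K.~Tucker, J.~Waldron and J.~Witaszek, \emph{An analogue of adjoint ideals and PLT singularities in mixed characteristic}, J. Algebraic Geom. \textbf{31} (2022).

\bibitem{MP} K.~Madapusi Pera, \emph{The Tate conjecture for K3 surfaces in odd characteristic}, Invent. Math. \textbf{201} (2015).

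\bibitem{Matsumoto} Y.~Matsumoto, \emph{Good reduction of K3 surfaces}, Math. Z. \textbf{279} (2015).

\bibitem{MM} T.~Matsusaka and D.~Mumford, \emph{Two fundamental theorems on deformations of polarized varieties}, Amer. J. Math. \textbf{86} (1964).

\bibitem{Maulik} D.~Maulik, \emph{Supersingular K3 surfaces for large primes}, Duke Math. J. \textbf{163} (2014).

\bibitem{NO} N.~Nygaard and A.~Ogus, \emph{Tate's conjecture for K3 surfaces of finite height}, Ann. of Math. \textbf{122} (1985).

\bibitem{O79} A.~Ogus, \emph{Supersingular K3 crystals}, Ast\'erisque \textbf{64} (1979).

\bibitem{O83} A.~Ogus, \emph{A crystalline Torelli theorem for supersingular K3 surfaces}, in Arithmetic and geometry II, Progr. Math. 36, Birkh\"auser, 1983.

\bibitem{Oh} H.~Oh, \emph{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. \textbf{113} (2002).

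\bibitem{T16} L.~Taelman, \emph{K3 surfaces over finite fields with given $L$-function}, Algebra Number Theory \textbf{10} (2016).

\bibitem{T20} L.~Taelman, \emph{Ordinary K3 surfaces over a finite field}, J. Reine Angew. Math. \textbf{761} (2020).

\bibitem{Takamatsu} T.~Takamatsu, \emph{On the finiteness of twists of irreducible symplectic varieties}, arXiv:2106.11651.

\bibitem{TY} T.~Takamatsu and S.~Yoshikawa, \emph{Minimal model program for semi-stable threefolds in mixed characteristic}, J. Algebraic Geom. \textbf{32} (2023).

\bibitem{Weil} A.~Weil, \emph{Adeles and algebraic groups}, Progr. Math. 23, Birkh\"auser, 1982.

\end{thebibliography}

\end{document}
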